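\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\def\EE{\mathbb E}\def\PP{\mathbb P}\def\RR{\mathbb R}
\def\cF{\mathcal F}\def\cX{\mathcal X}\def\1{\mathbf 1}
\def\eps{\varepsilon}

\begin{document}

\title[Universality for sublinear stochastic heat equations]
{Universal long time limits and moment asymptotics for sublinear stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stochastic heat equation on the line with $m$ components, space-time white noise, and a positive continuous noise coefficient that is regularly varying at infinity with index $\beta\in(0,1)$. If $m\ge2$, or if $m=1$ and $\beta<3/4$, the solution has a self-similar, non-Gaussian scaling limit at large times that depends only on $m$ and $\beta$. This gives the exact long time asymptotics of all absolute moments. The threshold $3/4$ is sharp. Above it we compute the moment exponents of the scalar equation with Lipschitz coefficient and find that they are intermittent.
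\end{abstract}

\maketitle

\section{Introduction}

The long time behavior of the stochastic heat equation
\begin{equation}\label{she}
\frac{\partial}{\partial t}u_t(x)=\frac12\Delta u_t(x)+\sigma(u_t(x))\dot W(t,x),\qquad (t,x)\in\RR_+\times\RR,
\end{equation}
is best understood for three coefficients, each with an exact structure. A constant $\sigma$ gives a Gaussian field, $\sigma(u)=\sqrt u$ gives the density of super-Brownian motion (sBm), and $\sigma(u)=u$ gives the parabolic Anderson model. In this paper $u$ takes values in $\RR^m$, the coefficient $\sigma$ is scalar, and $\dot W$ consists of $m$ independent space-time white noises.

For sBm started from a positive constant, Hu, Wang, Xia and Zheng \cite{HWXZ} showed that the $n$-th moment grows like $t^{(n-1)/2}$. They placed this result in the family $\sigma(u)=u^\beta$, $0\le\beta\le1$, which connects the three models. The spatial peaks of sBm were later described precisely by Hong \cite{Hong}. For general coefficients growing like $|u|^\beta$, Chen and Xia \cite{CX} bounded the $n$-th moment by a constant times $t^{n/(4(1-\beta))}$. They observed that this bound is not sharp for sBm, and expected that it is not sharp in general. Related limit theorems are known when the coefficient is a function of the Brownian sheet instead of the solution \cite{KN}, and in two space dimensions with attenuated noise \cite{DG}.

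We determine the long time behavior of the whole field when $\sigma$ is sublinear and does not vanish. Throughout, $\sigma:\RR^m\to[0,\infty)$ is continuous, $u_0$ is deterministic and uniformly continuous, and
\begin{equation}\label{growth}
|u_0|\le\Gamma,\qquad \sigma(z)\le\Gamma(1+|z|)^{\beta'}\qquad\text{for some }\Gamma<\infty,\ \beta'\in(0,1).
\end{equation}
Write $p_t$ for the heat kernel and $P_t$ for the heat semigroup. A \emph{solution} is a jointly continuous adapted field, on some filtered probability space carrying $W$, such that $\sup_{t\le T,x}\EE|u_t(x)|^2<\infty$ for all $T$ and
\[
u_t(x)=P_tu_0(x)+\int_0^t\int_\RR p_{t-s}(x-y)\sigma(u_s(y))W(ds,dy).
\]
Solutions exist (Lemma \ref{lem_tight}), and we do not assume that they are unique. A solution is \emph{non-sticky} if, almost surely, $\sigma(u_t(x))\neq0$ for Lebesgue almost every $(t,x)$.

\begin{hypothesis}\label{h1}
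$\sigma$ is strictly positive, and $\sigma(z)/\rho(|z|)\to1$ as $|z|\to\infty$, where $\rho:[0,\infty)\to(0,\infty)$ is continuous and regularly varying at infinity with index $\beta\in(0,1)$.
\end{hypothesis}

\begin{hypothesis}\label{h2}
Either $m\ge2$ and $0<\beta<1$, or $m=1$ and $0<\beta<\frac34$.
\end{hypothesis}

On bounded sets, Hypothesis \ref{h1} asks only for continuity and positivity. Let
\[
\alpha=\frac1{2(1-\beta)},\qquad h(r)=\min\{a>0:\ a=\sqrt r\,\rho(a)\},\quad r\ge1 .
\]
The function $h$ is regularly varying with index $\alpha$. If $\rho(a)/a^\beta\to c$, then $h(\sqrt t)$ is asymptotic to $c^{1/(1-\beta)}t^{1/(4(1-\beta))}$. Note that $\beta<\frac34$ means $\alpha<2$. Our main result is the following.

\begin{theorem}\label{thm}
Assume Hypothesis \ref{h2}. There is a continuous random field $U$, whose law depends only on $m$ and $\beta$, with the following properties.
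\begin{enumerate}[(i)]
\item For every $\sigma$ satisfying Hypothesis \ref{h1} with index $\beta$, every $u_0$, and every solution $u$ to \eqref{she},
\[
\Big(\frac{u_{r^2t}(rx)}{h(r)}\Big)_{t\ge0,\,x\in\RR}\longrightarrow U\qquad\text{as }r\to\infty,
\]
in law for the topology of locally uniform convergence.
\item For every initial condition, the equation
\begin{equation}\label{lim}
\frac{\partial}{\partial t}u_t(x)=\frac12\Delta u_t(x)+|u_t(x)|^\beta\dot W(t,x)
\end{equation}
has a non-sticky solution, unique in law. The field $U$ is the one started from $0$.
\item $U$ is stationary in $x$ and is not Gaussian. For each $r>0$ the field $r^{-\alpha}U_{r^2t}(rx)$ has the law of $U$. Moreover, $\PP(U_t(x)=0)=0$ for all $t>0$ and $x\in\RR$.
\end{enumerate}
\end{theorem}

It is routine that subsequential limits in (i) solve \eqref{lim} with zero initial condition. The difficulty is that this does not identify them. The zero field is one solution. For $m=1$ and $\beta<\frac34$, Mueller, Mytnik and Perkins \cite{MMP} constructed another, following \cite{BMP} for $\beta<\frac12$. Uniqueness in law among nonnegative solutions \cite{My,NN} does not help, since a nonzero limit has mean zero and so takes both signs. The criterion in (ii) is modeled on the one of Engelbert and Schmidt for $dX=|X|^\beta dB$; see \cite{ES,BBC}. For $m\ge2$, the theorem shows in particular that \eqref{lim} is ill-posed for every $\beta<1$. Hence the Mytnik--Perkins uniqueness theorem \cite{MP} for H\"older exponents above $\frac34$ does not extend to systems. The analogous fact for ordinary stochastic equations goes back to \cite{WY}.

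The main step of the proof is a lower bound for $\iint\sigma(u)^2$ near a parabolic box, uniform over the size of the box and over the past. Divide a box into $L^3$ boxes that are $L$ times narrower. The noise in each small box creates a mass of relative size $\mu\approx L^{-1-\alpha}$. A scalar martingale of size $\mu$ reaches size one with probability about $\mu$, so the bound should pass to the large box when $L^3\mu\gg1$, that is, when $\alpha<2$. The same balance underlies \cite{MMP}. In our setting the small boxes are dependent and their masses can cancel. We deal with this by proving pathwise inequalities that hold up to a stochastic integral with a bounded integrand, because such inequalities can be summed over boxes. For $m\ge2$ the mass is an isotropic martingale, which grows much more easily, and the threshold disappears.

The lower bound implies that every limit is non-sticky. We then identify the limit through a Fourier version of Mytnik's approximate duality \cite{My}, in which the dual process is killed at its first large jump. The error made by this killing is concentrated where the solution is close to zero.

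Theorem \ref{thm} gives the exact long time moment asymptotics.

\begin{proposition}\label{prop_mom}
Under Hypotheses \ref{h1} and \ref{h2}, for every real $n>0$ and every $x\in\RR$,
\[
\lim_{t\to\infty}\frac{\EE|u_t(x)|^n}{h(\sqrt t)^n}=\EE|U_1(0)|^n\in(0,\infty).
\]
\end{proposition}

For these coefficients, therefore, the power of $t$ in \cite{CX} is sharp. Outside Hypothesis \ref{h2} the picture changes. If $m=1$ and $\beta\ge\frac34$, the rescaled fields converge to zero, by Lemma \ref{lem_tight} and pathwise uniqueness for \eqref{lim} (see \cite{MP} for $\beta>\frac34$ and \cite{LXY} for $\beta=\frac34$). Our lower bound still determines the moment exponents.

\begin{proposition}\label{prop_int}
Let $m=1$, let $u_0$ be constant, and let $\sigma$ be Lipschitz and satisfy Hypothesis \ref{h1}. For every real $n\ge1$ and every $x\in\RR$,
\[
\lim_{t\to\infty}\frac{\log\EE|u_t(x)|^n}{\log t}=
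\begin{cases}
\dfrac{n}{4(1-\beta)},&0<\beta<\frac34,\\[3mm]
1+\dfrac{n-1}{4(1-\beta)},&\frac34\le\beta<1.
\end{cases}
\]
\end{proposition}

Thus the norms $\|u_t(x)\|_{L^n(\Omega)}$ grow with different powers of $t$ exactly when $\beta>\frac34$. We do not obtain the constants for $m=1$ and $\beta\ge\frac34$.

The same method identifies the zero-noise limit of \eqref{lim}.

\begin{proposition}\label{prop_zero}
Assume Hypothesis \ref{h2}. Let $u^\eps$ solve \eqref{she} with $\sigma(z)=(|z|^{2\beta}+\eps^2)^{1/2}$ and a fixed initial condition $u_0$. As $\eps\downarrow0$, $u^\eps$ converges in law to the non-sticky solution to \eqref{lim} started from $u_0$.
\end{proposition}

This coefficient corresponds to adding an independent noise $\eps\dot W'$ to \eqref{lim}. The case $m=1$, $\beta=\frac12$ shows how sensitive the asymptotics of sBm are to such a perturbation. For every $\eps>0$, Proposition \ref{prop_mom} replaces the order $t^{(n-1)/2}$ of \cite{HWXZ} by $t^{n/2}$, with a constant that does not depend on $\eps$.

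\section{Proof of Theorem \ref{thm}}

Sections \ref{ss_step} and \ref{ss_lb} prove the lower bound. Section \ref{ss_zero} shows that limits are non-sticky, Section \ref{ss_dual} proves uniqueness, and Section \ref{ss_end} completes the proof.

Given $\sigma$ and a function $h:(0,\infty)\to(0,\infty)$, put
\[
\sigma_r(z)=\frac{\sqrt r\,\sigma(h(r)z)}{h(r)}.
\]
If $u$ solves \eqref{she}, then $u_{r^2t}(rx)/h(r)$ solves it with coefficient $\sigma_r$. We call the pair $(\sigma,h)$ \emph{admissible}, with constants $q,\kappa\in(0,1]$ and $\bar\alpha>0$, if $h(r)^2/r\to0$ as $r\downarrow0$ and
\begin{equation}\label{adm}
\sigma_r(z)^2\ge\kappa\Psi(z),\qquad 1\le\frac{h(Lr)}{h(r)}\le\kappa^{-1}L^{\bar\alpha}
\end{equation}
for all $r>0$, $L\ge1$ and $z\in\RR^m$, where $\Psi(z)=|z|^q\wedge|z|^{2-q}$. For example, if $\sigma(z)\ge|z|^\beta$, then $(\sigma,r^\alpha)$ is admissible with $q=\beta\wedge(1-\beta)$, $\kappa=1$ and $\bar\alpha=\alpha$.

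In Sections \ref{ss_step} and \ref{ss_lb} we fix an admissible pair and a solution $u$. Unless stated otherwise, the positive constants $c,C$ there depend only on $m,q,\kappa,\bar\alpha$. Set
\[
\gamma=1\ \text{ if }m=1,\qquad \gamma=\frac1{1+\bar\alpha}\ \text{ if }m\ge2,\qquad \lambda=\frac{\gamma q}{10}.
\]
A \emph{cell} of scale $r$ is a set $D=(t,t+r^2]\times(x,x+r]$ with $t\ge2r^2$. Its \emph{window} is the time interval $[t-2r^2,t+3r^2]$. Define $\cF_D=\cF_{t-2r^2}$ and
\[
w_D(s,y)=\1_{[t-2r^2,t+3r^2]}(s)\,e^{-\lambda|y-x|/r},\qquad
A_D=\frac1{(rh(r))^2}\iint w_D\,\sigma(u)^2\,ds\,dy .
\]
Let $\cX_D$ be the set of random variables
\[
\frac1{rh(r)}\iint\sigma(u_s(y))\,g(s,y)\cdot W(ds,dy),\qquad g\text{ predictable},\quad|g|\le w_D.
\]
This set is convex and symmetric, and its elements have mean zero given $\cF_D$. The letter $X$ denotes an element of $\cX_D$ that may change from line to line.

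\subsection{The one-step estimate}\label{ss_step}

We work in the \emph{coordinates of $D$}, that is, we replace $u$ by $u_{t+r^2s}(x+ry)/h(r)$ and rescale the noise accordingly. The cell becomes $(0,1]^2$ and its window becomes $[-2,3]$. The coefficient $\varsigma=\sigma_r(u)$ satisfies $\varsigma^2\ge\kappa\Psi(u)$. The elements of $\cX_D$ are the integrals $\iint\varsigma g\cdot dW$ with $|g|\le\1_{[-2,3]}(s)e^{-\lambda|y|}$. Define
\[
A_s=\int_{-2}^s\!\int e^{-\lambda|y|}\varsigma^2\,dy\,ds',\qquad
b_s=\int e^{-\gamma|y|/4}|u_s(y)|^2dy,\qquad B_s=\int_{-1}^sb_{s'}\,ds'.
\]
Then $A_D=A_3$. Put $\Theta=(A_3+B_3)\wedge1$. The first lemma controls the size of $u$ by the amount of noise.

\begin{lemma}\label{lem_l2}
There is $X\in\cX_D$ such that $\Theta\le C(A_D\wedge1+X)$.
\end{lemma}

\begin{proof}
Let $N_s=u_s-P_{s+2}u_{-2}$ and $H=L^2([-2,3]\times\RR,e^{-2\lambda|y|}ds\,dy)$. Then $N$ is the terminal value $\mathbf N_3$ of the continuous $H^m$-valued martingale
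\[
\mathbf N_s=\int_{-2}^s\!\int k_{s',y'}\,\varsigma\,W(ds',dy'),\qquad k_{s',y'}(t,y)=\1_{\{t>s'\}}p_{t-s'}(y-y'),
\]
and $\|k_{s',y'}\|_H\le Ce^{-\lambda|y'|}$.

Suppose that $A_3\le1$. For $j\in\mathbb Z$ let $R_j=(-1,3)\times(j-1,j+1)$ and $R_j^*=(-2,3)\times(j-2,j+2)$. Then $\psi_j:=\iint_{R_j^*}\Psi(u)\le Ce^{\lambda|j|}A_3$. H\"older's inequality on $\{|u|\le1\}$ gives $\iint_{R_j^*}|u|^q\le\psi_j+C\psi_j^{q/(2-q)}$. Hence $\|u\|_{L^q(R_j^*)}^2\le Ce^{2\lambda|j|/q}A_3$. Since $u-N$ solves the heat equation, Lemma \ref{lem_cal} yields
\[
\iint_{R_j}|u|^2\le Ce^{2\lambda|j|/q}\big(A_3+\|\mathbf N_3\|^2\big).
\]
As $2\lambda/q<\gamma/4$, summing over $j$ gives $B_3\le C(A_3+\|\mathbf N_3\|^2)$ on $\{A_3\le1\}$.

Let $\tau$ be the first time at which $A_s=1$ or $\|\mathbf N_s\|=1$, with $\tau=3$ if there is none. Whether $\tau<3$ or $\tau=3$, we have $\Theta\le C(A_\tau+\|\mathbf N_\tau\|^2)$. It\^o's formula and the bound on $\|k_{s',y'}\|_H$ give $\|\mathbf N_\tau\|^2\le C(A_\tau+X)$. Finally, $A_\tau\le A_D\wedge1$.
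\end{proof}

The next lemma quantifies how a fluctuation of size $\mu$ grows to size one. Let
\[
V_s=\int_{-1}^s\!\int e^{-2|y|}\varsigma^2\,dy\,ds',\qquad V=V_2 .
\]

\begin{lemma}\label{lem_step}
For every $\mu\in(0,1]$ there is $X\in\cX_D$ such that
\[
\mu^{\gamma-2}(V\wedge\mu^2)\le C\big(A_D\wedge1+\mu^{\gamma-1}X\big).
\]
\end{lemma}

\begin{proof}
Let $\phi_s=P_{3-s}e^{-|\cdot|}$, so that $ce^{-|y|}\le\phi_s(y)\le Ce^{-|y|}$ for $s\in[-1,3]$. The process $M_s=\int\phi_su_s\,dy$ is a martingale in $\RR^m$, with
\[
dM_s=\int\phi_s\varsigma\,W(ds,dy),\qquad d\langle M^i,M^j\rangle_s=\delta_{ij}a_s\,ds,\qquad a_s=\int\phi_s^2\varsigma^2dy .
\]
Fix an integer $\ell$ with $\eta:=(2-\gamma)/\ell\le\gamma q/4$. Put $\gamma_j=\gamma+j\eta$ for $0\le j\le\ell$, so that $\gamma_\ell=2$.

\smallskip
\textbf{Step 1.} We claim that, for each $s$ and $j$,
\begin{equation}\label{dich}
|M_s|^{\gamma_j}\le Cb_s\qquad\text{or}\qquad|M_s|^{2-\eta}\le Ca_s .
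\end{equation}
The Cauchy--Schwarz inequality gives $|M_s|^2\le Cb_s$. So we may assume that $|M_s|\le1$ and $b_s<|M_s|^\gamma$. For $\theta\in\{q/4,1/2\}$ let $\theta'=\frac12-\frac{\gamma\theta}4$. The inequality $|z|\le\Psi(z)^{\theta'}|z|^{2\theta}$ holds with $\theta=q/4$ for $|z|\le1$, and with $\theta=1/2$ for $|z|>1$. Also $\theta+\theta'<1$ and
\[
e^{-|y|}=\big(e^{-2|y|}\big)^{\theta'}\big(e^{-\gamma|y|/4}\big)^{\theta}e^{-\gamma\theta|y|/4}.
\]
By H\"older's inequality, $|M_s|\le Ca_s^{\theta'}b_s^\theta$ for one of the two values of $\theta$. Hence $a_s\ge c|M_s|^{(1-\gamma\theta)/\theta'}$. Since $(1-\gamma\theta)/\theta'\le2-\gamma\theta\le2-\eta$, the claim follows.

\smallskip
\textbf{Step 2.} We construct a Lyapunov function. For $z\in\RR^m$ let $\bar z=(\mu^2+|z|^2)^{1/2}$ and $f_j(z)=\bar z^{\gamma_j}-\mu^{\gamma_j}$. Then
\[
0\le f_j(z)\le\bar z^{\gamma_j-2}|z|^2\le|z|^{\gamma_j},\qquad
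\Delta f_j(z)=\gamma_j\bar z^{\gamma_j-4}\big(m\mu^2+(m+\gamma_j-2)|z|^2\big).
\]
Our choice of $\gamma$ ensures $m+\gamma-2\ge0$. Thus $\Delta f_0\ge c\mu^{\gamma-2}\1_{\{|z|\le\mu\}}$, and $\Delta f_j\ge c\bar z^{\gamma_j-2}$ for $j\ge1$. By \eqref{dich}, there is $C_*$ independent of $\mu$ such that
\[
f_j(M_s)\le C_*\big(a_s\Delta f_{j+1}(M_s)+b_s\big)\quad(j<\ell),\qquad f_\ell(M_s)\le C_*b_s .
\]
Define
\[
F(s,z)=\sum_{j=0}^\ell c_j(3-s)^{\ell+1-j}f_j(z),\qquad c_{j+1}=2(\ell+1)C_*c_j,
\]
with $c_0>0$ so small that $\sum_jc_j4^{\ell+1-j}\le1$. Then $F\le1$ for $|z|\le1$ and $s\in[-1,3]$. Up to a multiple of $b_s$, the time derivative of the $j$-th term is compensated by the Laplacian of the next one. Therefore
\begin{equation}\label{drift}
\Big(\partial_sF+\frac{a_s}2\Delta F\Big)(s,M_s)\ge c\mu^{\gamma-2}\1_{\{|M_s|\le\mu,\ s\le2\}}a_s-Cb_s .
\end{equation}
We have $|\nabla f_j|\le2\bar z^{\gamma_j-1}$ everywhere, and $f_j\ge c\bar z^{\gamma_j}$ for $|z|\ge\mu$. Hence $|\nabla F|\le C\mu^{\gamma-1}$ for $|z|\le1$, and $|\nabla F|\le CF$ for $|z|\ge1$.

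Let $\chi$ be smooth, concave and nondecreasing, with $\chi(y)=y$ for $y\le1$ and $\chi(y)=2$ for $y\ge3$. Put $S_s=\chi(F(s,M_s))$. The gradient bounds give $|\chi''(F)||\nabla F|^2\le C$. By It\^o's formula and \eqref{drift},
\begin{equation}\label{ito}
dS_s\ge c\mu^{\gamma-2}\1_{\{|M_s|\le\mu,\ s\le2\}}a_s\,ds-C(a_s+b_s)\,ds+G_s\cdot dM_s,
\end{equation}
where $G_s=(\chi'(F)\nabla F)(s,M_s)$ satisfies $|G_s|\le C\mu^{\gamma-1}$.

\smallskip
\textbf{Step 3.} Let
\[
\tau=\inf\{s\ge-1:A_s+B_s\ge1\}\wedge3,\qquad
\tau_0=\inf\{s\ge-1:|M_s|\ge\mu\}\wedge\tau\wedge2 .
\]
Since $0\le S\le2$ and $S_3=0$, we have $S_\tau\le2\Theta$. Also $\int_{-1}^\tau(a_s+b_s)ds\le C\Theta$. Integrate \eqref{ito} over $[-1,\tau]$ and over $[\tau_0,\tau]$, and add the results. This gives
\begin{equation}\label{added}
\mu^{\gamma-2}\int_{-1}^{\tau_0}a_s\,ds+S_{\tau_0}\le C(\Theta+\mu^{\gamma-1}X).
\end{equation}
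If $\tau_0=2$, then $V\le C\int_{-1}^{\tau_0}a_s\,ds$. If $\tau_0<2$, then either $\Theta=1$, or $|M_{\tau_0}|\ge\mu$ and hence $S_{\tau_0}\ge c\mu^\gamma$. In every case,
\[
\mu^{\gamma-2}(V\wedge\mu^2)\le C\Big(\mu^{\gamma-2}\int_{-1}^{\tau_0}a_s\,ds+S_{\tau_0}+\Theta\Big).
\]
We conclude by \eqref{added}, Lemma \ref{lem_l2} and $\mu^{\gamma-1}\ge1$.
\end{proof}

\subsection{The lower bound}\label{ss_lb}

\begin{lemma}\label{lem_lb}
Let $(\sigma,h)$ be admissible and let $u$ be a non-sticky solution to \eqref{she}.
\begin{enumerate}[(i)]
\item If $m\ge2$ or $\bar\alpha<2$, there is $c_*=c_*(m,q,\kappa,\bar\alpha)>0$ such that
\begin{equation}\label{nd}
\EE[A_D\wedge1\mid\cF_D]\ge c_*\qquad\text{for every cell }D.
\end{equation}
\item Suppose $m=1$, $\bar\alpha\ge2$ and $\inf\sigma>0$. For each $\eps>0$ there is $c_\eps>0$, depending also on $(\sigma,h)$, such that $\EE A_D\ge c_\eps r^{2-\bar\alpha-\eps}$ for every cell of scale $r\ge1$.
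\end{enumerate}
\end{lemma}

\begin{proof}
Let $L\ge2/\lambda$ be a multiple of $5$, to be chosen large. A cell $D$ of scale $r$ is the disjoint union of $L^{3k}$ cells $D'$ of scale $rL^{-k}$. Let $Y_k(D)$ be the fraction of them with $A_{D'}\ge1$. Then
\[
Y_0(D)\le A_D\wedge1,\qquad Y_{k+1}(D)=L^{-3}\sum_iY_k(D_i),
\]
where the $D_i$ are the $L^3$ subcells of scale $r/L$. Recall that $\sigma(u)$ is continuous and that $r/h(r)^2\to\infty$ as $r\downarrow0$. Thus $A_{D'}\to\infty$ along cells shrinking to a point where $\sigma(u)\ne0$. Since $u$ is non-sticky,
\begin{equation}\label{ylim}
Y_k(D)\to1\quad\text{a.s. as }k\to\infty.
\end{equation}

Use the coordinates of $D$, and put $\mu=h(r/L)/(Lh(r))$, so that $\kappa L^{-1-\bar\alpha}\le\mu\le1$. Then $A_{D_i}=\mu^{-2}\iint w_{D_i}\varsigma^2$, and the elements of $\cX_{D_i}$ are the integrals $\mu^{-1}\iint\varsigma g\cdot dW$ with $|g|\le w_{D_i}$. Each time lies in at most six distinct windows of the $D_i$. Summing a geometric series in space and using $\lambda L\ge2$, we get
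\begin{equation}\label{overlap}
\sum_iw_{D_i}(s,y)\le C\1_{[-1,2]}(s)e^{-2|y|},\qquad\text{hence}\qquad\sum_iA_{D_i}\le C\mu^{-2}V .
\end{equation}
The constants $C$ in this proof do not depend on $L$.

\smallskip
\textbf{Case 1: $m=1$.} Suppose that for every cell $D$ there is $X\in\cX_D$ with
\begin{equation}\label{ind1}
Y_k(D)\le K_k(A_D\wedge1+X).
\end{equation}
This holds for $k=0$ with $K_0=1$. Sum \eqref{ind1} over the $D_i$ and use \eqref{overlap}. The variable $Y=Y_{k+1}(D)/(1\vee CK_kL^{-3})$ then satisfies
\[
Y\le1,\qquad Y\le\mu^{-2}V+\mu^{-1}Z_2,\qquad Z_s=\int_{-1}^s\!\int\varsigma g\,dW,\quad|g|\le e^{-2|y|}.
\]
Let $\tau$ be the first time at which $V_s=\mu^2$ or $|Z_s|=\mu$, with $\tau=2$ if there is none. Then
\[
Y\le2\mu^{-2}(V_\tau+Z_\tau^2)+\mu^{-1}Z_\tau,
\]
because the right side is at least $1$ when $\tau<2$. It\^o's formula gives $Z_\tau^2\le V_\tau+2\int_{-1}^\tau Z\,dZ$, where $|Z|\le\mu$. By Lemma \ref{lem_step} with $\gamma=1$,
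\[
Y\le4\mu^{-2}(V\wedge\mu^2)+5\mu^{-1}X\le C\mu^{-1}(A_D\wedge1+X'),\qquad X,X'\in\cX_D .
\]
So \eqref{ind1} holds for $k+1$ with $K_{k+1}=C_1L^{1+\bar\alpha}(1\vee K_kL^{-3})$, where $C_1$ does not depend on $L$. By induction,
\[
K_k\le L^3\big(1\vee C_1L^{\bar\alpha-2}\big)^k .
\]
If $\bar\alpha<2$, choose $L$ with $C_1L^{\bar\alpha-2}\le1$. Taking conditional expectations in \eqref{ind1} and using \eqref{ylim} gives \eqref{nd} with $c_*=L^{-3}$.

For (ii), choose $L$ with $C_1\le L^\eps$. Since $\inf\sigma>0$, there is $r_0\in(0,1)$ such that $A_{D'}\ge1$ for all cells of scale at most $r_0$. Take the least $k$ with $rL^{-k}\le r_0$. Then $Y_k(D)=1$, and so $\EE A_D\ge1/K_k\ge c_\eps r^{2-\bar\alpha-\eps}$.

\smallskip
\textbf{Case 2: $m\ge2$.} Let $K=L^2/10$ and write $\EE_D=\EE[\,\cdot\mid\cF_D]$. We show by induction that, for every cell,
\begin{equation}\label{ind2}
\EE_D[Y_k(D)]\le K\,\EE_D[A_D\wedge1].
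\end{equation}
This is clear for $k=0$. Partition the subcells $D_i$ into chains, each consisting of every fifth cell above a fixed spatial interval. A chain has $2K$ cells, and their windows do not overlap. List one chain in time order as $D_1,\dots,D_{2K}$, and put $T_i=\sum_{j\le i}(A_{D_j}\wedge1)$ and $T=T_{2K}$. As $T_{i-1}$ is $\cF_{D_i}$-measurable, the induction hypothesis gives
\[
\EE_D\sum_{i=1}^{2K}Y_k(D_i)\1_{\{T_{i-1}<1\}}\le K\,\EE_D\sum_{i=1}^{2K}(A_{D_i}\wedge1)\1_{\{T_{i-1}<1\}}\le2K\,\EE_D[T\wedge1].
\]
On $\{T\ge1\}$ we use $Y_k\le1$. It follows that the average of $Y_k$ over the chain has conditional mean at most $2\EE_D[T\wedge1]$. By \eqref{overlap}, $T\le C\mu^{-2}V$. Averaging over the chains and applying Lemma \ref{lem_step},
\[
\EE_D[Y_{k+1}(D)]\le C\mu^{-2}\EE_D[V\wedge\mu^2]\le C\mu^{-\gamma}\EE_D[A_D\wedge1]\le CL\,\EE_D[A_D\wedge1].
\]
For large $L$ we have $CL\le K$, which closes the induction. Now \eqref{ylim} and \eqref{ind2} give \eqref{nd}.
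\end{proof}

\subsection{The zero set}\label{ss_zero}

The bound \eqref{nd} passes to weak limits. The next lemma recovers non-stickiness from it.

\begin{lemma}\label{lem_null}
Let $u$ solve \eqref{lim}, and define $A_D$ with $h(r)=r^\alpha$ and some $\lambda>0$. If \eqref{nd} holds for some $c_*>0$ in the natural filtration of $u$, then $u$ is non-sticky.
\end{lemma}

\begin{proof}
Fix $t>0$ and $x\in\RR$. Let $r_k=2^{-k}\sqrt t$ and $Q_k=(t-r_k^2,t)\times(x-r_k,x+r_k)$. Let $d_k$ be the fraction of $Q_{k+1}$ on which $u\neq0$. By the Lebesgue density theorem for the parabolic metric, $d_k\to0$ at almost every point $(t,x)$ of the zero set. By Fubini's theorem, it therefore suffices to prove that $\PP(d_k\to0)=0$.

Let $N^k$ be the stochastic convolution of the heat kernel with $\1_{Q_k}|u|^\beta\dot W$, and set
\[
I_k=r_k^{-2\alpha-2}\iint_{Q_k}|u|^{2\beta},\qquad J_k=r_k^{-2\alpha-3}\iint_{Q_k}|N^k|^2 .
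\]
These are the scale invariant normalizations, since $2\alpha\beta+3=2\alpha+2$. The field $u-N^k$ solves the heat equation in $Q_k$. After rescaling $Q_k$ to unit size, H\"older's inequality and Lemma \ref{lem_cal} with exponent $2\beta$ give
\begin{equation}\label{rec}
I_{k+1}\le Cd_k^{1-\beta}(I_k+J_k^\beta).
\end{equation}
As in Lemma \ref{lem_l2}, $J_k$ is the squared norm of the terminal value of a Hilbert space martingale. Its bracket is at most $C$ times the running integral that defines $I_k$. Stopping when that integral exceeds $2y$ and using Chebyshev's inequality, we get
\[
\PP(J_k^\beta\ge y,\ I_k\le2y)\le Cy^{1-1/\beta},\qquad y>0 .
\]
Thus $\xi_k=J_k^\beta\1_{\{J_k^\beta>I_k\}}$ satisfies $\PP(y\le\xi_k<2y)\le Cy^{1-1/\beta}$. Let $\theta=1-\beta$, which is less than $1/\beta-1$. Then $\sup_k\EE\xi_k^\theta<\infty$, and Fatou's lemma gives $\liminf_nn^{-1}\sum_{k\le n}\xi_k^\theta<\infty$ a.s.

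On $\{d_k\to0\}$, \eqref{rec} shows that, for each $\eps\in(0,\frac12)$, $I_{k+1}^\theta\le\eps(I_k^\theta+\xi_k^\theta)$ for all large $k$. Hence $\sum_{k\le n}I_k^\theta\le O(1)+2\eps\sum_{k\le n}\xi_k^\theta$. Since $\eps$ is arbitrary,
\begin{equation}\label{small}
\liminf_{n\to\infty}\frac1n\sum_{k\le n}I_k^\theta=0\qquad\text{a.s. on }\{d_k\to0\}.
\end{equation}

Let $D_k$ be the cell of scale $r_k/4$ with left endpoint $x$ and window $[t-r_k^2,t-\frac{11}{16}r_k^2]$. These windows are disjoint and ordered in time. By \eqref{nd} and the law of large numbers for bounded martingale differences,
\begin{equation}\label{large}
\liminf_{n\to\infty}\frac1n\sum_{k\le n}(A_{D_k}\wedge1)\ge c_*\qquad\text{a.s.}
\end{equation}
For $j<k$ and $|y-x|\ge r_{j+1}$, we have $w_{D_k}\le\exp(-\lambda2^{k-j})$. Hence
\[
A_{D_k}\le C\sum_{j=0}^k2^{-(k-j)}I_j+\eps_k,
\]
where $\eps_k$ is the contribution of $|y-x|\ge r_0$ and satisfies $\sum_k\EE\eps_k<\infty$. It follows that $\sum_{k\le n}(A_{D_k}\wedge1)\le C\sum_{k\le n}I_k^\theta+O(1)$ a.s. Together with \eqref{small} and \eqref{large}, this gives $\PP(d_k\to0)=0$.
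\end{proof}

\begin{lemma}\label{lem_closed}
Let $(\sigma^n,h^n)$ be admissible with the same constants, where $m\ge2$ or $\bar\alpha<2$. Let $u^n$ be non-sticky solutions with coefficients $\sigma^n$, and let \eqref{growth} hold uniformly in $n$. Suppose that $\sigma^n(z)\to|z|^\beta$ and $u_0^n\to u_0$ locally uniformly, and that $h^n(r)\to r^\alpha$ for each $r>0$. Then $(u^n)$ is tight, and every limit point is a non-sticky solution to \eqref{lim} started from $u_0$.
\end{lemma}

\begin{proof}
Lemma \ref{lem_tight} gives tightness and shows that a limit point $u$ solves \eqref{lim}. Fix a cell $D$ and a bounded continuous functional $\Xi\ge0$ of the path up to the start of its window. By Lemma \ref{lem_lb},
\[
\EE[\Xi(u^n)(A^n_D\wedge1)]\ge c_*\EE[\Xi(u^n)].
\]
In a Skorokhod representation, the moment bounds of Lemma \ref{lem_tight} give $A_D^n\to A_D$ in $L^1$. The inequality thus holds for $u$. This is \eqref{nd} in the natural filtration, and Lemma \ref{lem_null} applies.
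\end{proof}

\begin{lemma}\label{lem_occ}
Assume Hypothesis \ref{h2}, and let $u$ be a non-sticky solution to \eqref{lim}. For every $T>0$,
\[
\lim_{\delta\downarrow0}\ \sup_{y\in\RR}\int_0^T\!\int_{-1}^1\PP\big(|u_s(y+x)|\le\delta\big)\,dx\,ds=0 .
\]
\end{lemma}

\begin{proof}
Otherwise the integral is at least some $\eps>0$ along sequences $\delta_n\downarrow0$ and $y_n$. By the Arzel\`a--Ascoli theorem and Lemma \ref{lem_closed}, a subsequence of the translates $u_\cdot(y_n+\cdot)$ converges in law to a non-sticky solution $\tilde u$. Then $\EE\int_0^T\int_{-1}^1(1-|\tilde u|/\delta)_+\,dx\,ds\ge\eps$ for every $\delta>0$. Letting $\delta\downarrow0$ gives a contradiction.
\end{proof}

\subsection{The duality}\label{ss_dual}

\begin{lemma}\label{lem_uniq}
Under Hypothesis \ref{h2}, two non-sticky solutions to \eqref{lim} with the same initial condition have the same law.
\end{lemma}

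\begin{proof}
\textbf{Step 1: the dual process.} Let $\nu(dz)=c_{m,\beta}|z|^{-m-2\beta}dz$ on $\RR^m$, normalized so that $\int(1-\cos(z\cdot a))\nu(dz)=\frac12|a|^{2\beta}$. For $N\ge1$ put $k_N=\nu(|z|>N)$. Choose $\eps_N\in(0,1)$ with $\int_{|z|\le\eps_N}|z|^2\nu(dz)\le k_N/N$, and put $\Lambda_N=\nu(|z|>\eps_N)$. Splitting the integral at $\eps_N$ and $N$, we find
\begin{equation}\label{split}
\frac12|a|^{2\beta}=\Lambda_N-\int_{\eps_N<|z|\le N}e^{iz\cdot a}\nu(dz)-k_Ne_N(a),
\end{equation}
where
\[
e_N(a)=\psi(Na)-\frac1{k_N}\int_{|z|\le\eps_N}(1-\cos(z\cdot a))\nu(dz)
\]
and $\psi$ is the characteristic function of $\nu$ conditioned on $\{|z|>1\}$. Thus $|e_N(a)|\le|\psi(Na)|+|a|^2/N$. By the Riemann--Lebesgue lemma, $\psi$ vanishes at infinity. Lemma \ref{lem_occ} therefore shows that every non-sticky solution satisfies
\begin{equation}\label{err}
\lim_{N\to\infty}\ \sup_{y\in\RR}\int_0^T\!\int_{-1}^1\EE|e_N(u_s(y+x))|\,dx\,ds=0 .
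\end{equation}

Let $\varphi$ be a finite $\RR^m$-valued measure on $\RR$. On a separate probability space, with expectation $\mathbf E$, define a process $v$ with $v_0=\varphi$ as follows. It follows the heat flow until a clock rings. The rate of the clock is $\Lambda_N\|v_s\|_2^2$, which is locally integrable because $\|P_s\varphi\|_2^2=O(s^{-1/2})$. At a ring at time $s$, sample $y$ with density $|v_{s-}(y)|^2/\|v_{s-}\|_2^2$, and independently sample $z$ from $\nu$ conditioned on $\{|z|>\eps_N\}$. If $|z|\le N$, restart from $v_s=v_{s-}+z\delta_y$. If $|z|>N$, kill the process and set $(\zeta,Y)=(s,y)$. Put $\zeta=\infty$ if it is never killed. The probability of $n$ jumps without killing is at most $(1-k_N/\Lambda_N)^n$, so the process is well defined. Let $\pi_N$ be the law of $(\zeta,Y)$ on $\{\zeta<\infty\}$. It has mass at most one and does not depend on $u$.

\smallskip
\textbf{Step 2: the duality identity.} Fix $0\le t_0<t$, let $\tau=t-t_0$, and let $\Xi$ be $\cF_{t_0}$-measurable with $|\Xi|\le1$. For $0\le s\le\tau$ define
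\[
G(s,\varphi)=\EE\big[\Xi e^{i\langle u_{t-s},\varphi\rangle}\big],\qquad
R(s,\varphi,y)=\EE\big[\Xi e^{i\langle u_{t-s},\varphi\rangle}e_N(u_{t-s}(y))\big].
\]
Both functions are bounded. The process $s\mapsto\langle u_s,P_{t-s}\varphi\rangle$ is a martingale whose bracket has density $\int|P_{t-s}\varphi|^2|u_s|^{2\beta}dy$. Write $\varphi_s=P_s\varphi$. By It\^o's formula and \eqref{split}, $s\mapsto G(s,\varphi_s)$ is absolutely continuous, with derivative
\[
\int|\varphi_s(y)|^2\Big[\Lambda_NG(s,\varphi_s)-\int_{\eps_N<|z|\le N}G(s,\varphi_s+z\delta_y)\nu(dz)-k_NR(s,\varphi_s,y)\Big]dy .
\]
Multiply by $\exp(-\Lambda_N\int_0^s\|\varphi_{s'}\|_2^2ds')$ and integrate over $[0,\tau]$. If $s_1$ denotes the time of the first ring, the result is
\[
G(0,\varphi)=\mathbf E\big[G(s_1\wedge\tau,v_{s_1\wedge\tau});\ \zeta>s_1\wedge\tau\big]+\mathbf E\big[R(\zeta,v_{\zeta-},Y);\ \zeta\le s_1\wedge\tau\big].
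\]
The same identity holds from any starting time and measure. Iterating, we may replace $s_1$ by the time of the $n$-th ring. Letting $n\to\infty$,
\begin{equation}\label{dual}
G(0,\varphi)=\mathbf E[G(\tau,v_\tau);\ \zeta>\tau]+\mathbf E[R(\zeta,v_{\zeta-},Y);\ \zeta\le\tau].
\end{equation}

\smallskip
\textbf{Step 3: removing the error.} Take $\varphi$ with finite support, and let $\Phi_N(\tau,f)=\mathbf E[e^{i\langle f,v_\tau\rangle};\zeta>\tau]$. Apply \eqref{dual} to the translate $u^x_s=u_s(x+\cdot)$. This gives
\[
\Big|\EE\big[\Xi e^{i\langle u^x_t,\varphi\rangle}\big]-\EE\big[\Xi\,\Phi_N(t-t_0,u^x_{t_0})\big]\Big|
\le\int_{[0,t-t_0]\times\RR}\EE|e_N(u_{t-s}(x+y))|\,\pi_N(ds,dy).
\]
Integrate over $(t,x)\in[t_0,T]\times[-1,1]$. By Fubini's theorem, the integral of the right side is at most the supremum in \eqref{err}, so it tends to zero.

Now take two non-sticky solutions for which $(u_{t_1},\dots,u_{t_k})$ has the same law, where $0=t_1<\dots<t_k$. This holds for $k=1$. Let $t_0=t_k$ and let $\Xi$ be a function of $(u_{t_1},\dots,u_{t_k})$. The terms containing $\Phi_N$ agree for the two solutions. Hence $\EE[\Xi e^{i\langle u_t^x,\varphi\rangle}]$ agrees for almost every $(t,x)$ with $t>t_k$ and $|x|\le1$. By continuity it agrees at $x=0$ for every $t>t_k$. Since $\varphi$ and $\Xi$ are arbitrary, the laws of $(u_{t_1},\dots,u_{t_k},u_t)$ agree. Induction on $k$ proves the lemma.
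\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm}}\label{ss_end}

Under Hypothesis \ref{h1}, extend the function $h$ of the introduction by $h(r)=h(1)r^\alpha$ for $r<1$.

\begin{lemma}\label{lem_rv}
Under Hypothesis \ref{h1}, $(\sigma,h)$ is admissible with $q=\beta\wedge(1-\beta)$, any $\bar\alpha>\alpha$, and a suitable $\kappa$. The coefficients $\sigma_r$, $r\ge1$, satisfy \eqref{growth} uniformly, and $\sigma_r(z)\to|z|^\beta$ locally uniformly as $r\to\infty$.
\end{lemma}

\begin{proof}
The function $h$ is nondecreasing and is an asymptotic inverse of $a^2/\rho(a)^2$. So it is regularly varying with index $\alpha$ \cite[Theorem 1.5.12]{BGT}. The conditions on $h$ then follow from $\alpha>\frac12$ and Potter's bounds \cite[Theorem 1.5.6]{BGT}. For $\rho$, these bounds state that for each $\eps>0$,
\[
C_\eps^{-1}(a'/a)^{\beta-\eps}\le\rho(a')/\rho(a)\le C_\eps(a'/a)^{\beta+\eps},\qquad h(1)\le a\le a' .
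\]
The ratio $\sigma(z)/\rho(h(1)\vee|z|)$ is bounded above and away from zero. For $r\ge1$ we have $\sigma_r(z)=\sigma(h(r)z)/\rho(h(r))$. With $\hat z=|z|\vee(h(1)/h(r))$, it follows that
\[
c\,(\hat z^{\beta-\eps}\wedge\hat z^{\beta+\eps})\le\sigma_r(z)\le C(\hat z^{\beta-\eps}\vee\hat z^{\beta+\eps}).
\]
Since $q<2\beta<2-q$, taking $\eps$ small gives \eqref{adm} and \eqref{growth} for $r\ge1$. The convergence of $\sigma_r$ holds on compact sets avoiding $0$ by the uniform convergence theorem \cite[Theorem 1.5.2]{BGT}, and the last upper bound handles a neighborhood of $0$. Finally, $\sigma_1(z)^2\ge c|z|^q$ for all $z$. For $r<1$ this gives
\[
\sigma_r(z)^2=r^{-2\alpha\beta}\sigma_1(r^\alpha z)^2\ge cr^{\alpha(q-2\beta)}|z|^q\ge c\Psi(z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
For (ii), apply Lemma \ref{lem_closed} to the positive Lipschitz coefficients $(|z|^2+1/n)^{\beta/2}$, with $h^n(r)=r^\alpha$. This produces a non-sticky solution, whose law is unique by Lemma \ref{lem_uniq}. Let $U$ be the one started from $0$.

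For (i), fix $\bar\alpha>\alpha$, with $\bar\alpha<2$ if $m=1$, and let $r_n\to\infty$. The rescaled field solves \eqref{she} with the positive coefficient $\sigma^n=\sigma_{r_n}$, so it is non-sticky. Its initial condition tends to $0$ uniformly. Put $h^n(r)=h(r_nr)/h(r_n)$, which tends to $r^\alpha$. Rescaling $\sigma^n$ with $h^n$ at scale $r$ gives $\sigma_{r_nr}$. By Lemma \ref{lem_rv}, the pairs $(\sigma^n,h^n)$ therefore satisfy the assumptions of Lemma \ref{lem_closed}. By Lemma \ref{lem_uniq}, every limit point has the law of $U$.

For (iii), translating or rescaling $U$ gives a non-sticky solution started from $0$, which has the law of $U$ by (ii). Hence $\PP(U_t(x)=0)$ is the same for all $t>0$ and $x$, and it is zero by Fubini's theorem. Suppose that $U$ were Gaussian. For each test function $\varphi$, the martingale $\langle U_t,\varphi\rangle-\frac12\int_0^t\langle U_s,\varphi''\rangle ds$ would be Gaussian, so its bracket $\int_0^t\int|\varphi|^2|U|^{2\beta}$ would be deterministic. Then $|U_1(0)|$ would be deterministic. A centered Gaussian vector with deterministic norm is zero, which is a contradiction.
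\end{proof}

\section{Proofs of Propositions \ref{prop_mom}, \ref{prop_int} and \ref{prop_zero}}

Lemmas \ref{lem_rv} and \ref{lem_tight}, applied to the rescaled fields, show that under Hypothesis \ref{h1} alone,
\begin{equation}\label{upper}
\sup_{t\ge1,\,x\in\RR}\frac{\EE|u_t(x)|^n}{h(\sqrt t)^n}<\infty\qquad\text{for every }n>0.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop_mom}]
The variable $u_t(x)/h(\sqrt t)$ is the value at $(1,x/\sqrt t)$ of the field rescaled with $r=\sqrt t$. By Theorem \ref{thm}, it converges in law to $U_1(0)$, which is a.s. nonzero. Its powers are uniformly integrable by \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_int}]
By Proposition \ref{prop_mom} we may assume $\beta\ge\frac34$, that is, $\alpha\ge2$. The solution is unique and stationary in $x$. For $t>1$ the function $\mathcal L_t(n)=\log\EE|u_t(0)|^n/\log t$ is convex in $n$. We must show that it tends to $l(n)=1+(n-1)\alpha/2$ for $n\ge1$.

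We first prove the upper bound. Let $e(t)=\EE|u_t(0)-u_0|$. At time $s$, start solutions $\tilde u$, $\overline u$ and $\underline u$ from $u_0$, $u_s\vee u_0$ and $u_s\wedge u_0$, all with the noise of $u$. For Lipschitz $\sigma$, solutions with ordered initial conditions in $C_{\rm tem}$ (continuous with subexponential growth) remain ordered \cite[Section 2]{Sh}. Hence $|u-\tilde u|\le\overline u-\underline u$. Expectations follow the heat flow, so the right side has mean $e(s)$. This gives $e(s+t)\le e(s)+e(t)$, and therefore $\limsup_t\mathcal L_t(1)\le1$. By \eqref{upper}, $\limsup_t\mathcal L_t(N)\le N\alpha/2$ for every $N$. For $1\le n<N$, convexity gives
\[
\limsup_{t\to\infty}\mathcal L_t(n)\le\frac{N-n}{N-1}+\frac{n-1}{N-1}\cdot\frac{N\alpha}2 .
\]
The right side tends to $l(n)$ as $N\to\infty$.

For the lower bound, let $r=\sqrt{t/5}$ and let $D$ be a cell of scale $r$ with window $[0,t]$. By the It\^o isometry and stationarity,
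\[
\EE u_t(0)^2\ge\frac1{\sqrt{4\pi t}}\int_0^t\EE\,\sigma(u_s(0))^2ds\ge c\,h(r)^2\,\EE A_D .
\]
Apply Lemma \ref{lem_lb}(ii), and let $\eps\downarrow0$ and $\bar\alpha\downarrow\alpha$. We obtain $\liminf_t\mathcal L_t(2)\ge1+\alpha/2=l(2)$. For $1\le n<2$, write $2$ as a convex combination of $n$ and $3$. For $n>2$, write it as a convex combination of $1$ and $n$. Since $l$ is affine, convexity and the upper bound give $\liminf_t\mathcal L_t(n)\ge l(n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_zero}]
The coefficients are positive, dominate $|z|^\beta$, and converge to it uniformly. Apply Lemma \ref{lem_closed} with $h^n(r)=r^\alpha$, and then Lemma \ref{lem_uniq}.
\end{proof}

\appendix

\section{Two standard estimates}

\begin{lemma}\label{lem_tight}
Let $u^n$ be solutions to \eqref{she} whose coefficients $\sigma^n$ and initial conditions $u^n_0$ satisfy \eqref{growth} with the same $\Gamma$ and $\beta'$. Then
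\[
\sup_n\sup_{t\le T,\,x\in\RR}\EE|u^n_t(x)|^k<\infty\qquad\text{for all }T,k>0 .
\]
If $\sigma^n\to\sigma$ and $u_0^n\to u_0$ locally uniformly, then $(u^n)$ is tight in $C(\RR_+\times\RR;\RR^m)$, and every limit point is the law of a solution with data $(\sigma,u_0)$. In particular, solutions exist.
\end{lemma}

\begin{proof}
Let $M_k=\sup_{t\le T,x}\|u_t^n(x)\|_{L^k(\Omega)}$. For $k\beta'\ge2$, the Burkholder--Davis--Gundy inequality gives
\[
M_k\le\Gamma+C_k\Gamma T^{1/4}(1+M_{k\beta'})^{\beta'}.
\]
Starting from $M_2<\infty$, this shows that every $M_k$ is finite. Since $M_{k\beta'}\le M_k$ and $\beta'<1$, it then bounds $M_k$ uniformly in $n$. The usual heat kernel estimates \cite{Wa} bound the $L^k$ increments of the stochastic convolution by $C(|t-s|^{1/4}+|x-y|^{1/2})$. Tightness follows from Kolmogorov's criterion.

The moment bounds allow us to pass to the limit in the martingale problem. Thus, for a limit point $u$ and $\varphi\in C_c^\infty(\RR;\RR^m)$, the process $\langle u_t,\varphi\rangle-\frac12\int_0^t\langle u_s,\varphi''\rangle ds$ is a martingale with bracket $\int_0^t\int|\varphi|^2\sigma(u)^2$. Recover $W$ by dividing the martingale measure by $\sigma(u)$ where it is nonzero and using an independent white noise elsewhere. The weak and mild formulations are equivalent \cite[Theorem 2.1]{Sh}. Existence follows by taking $\sigma^n$ Lipschitz.
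\end{proof}

\begin{lemma}\label{lem_cal}
Let $R=(t_1,t_2)\times I$ and $R^*=(t_0,t_2)\times I^*$, where $t_0<t_1<t_2$ and $I,I^*$ are bounded open intervals with $\bar I\subset I^*$. Let $q\in(0,2]$. If $u-N$ solves the heat equation in $R^*$, then
\[
\|u\|_{L^2(R)}\le C\big(\|u\|_{L^q(R^*)}+\|N\|_{L^2(R^*)}\big),
\]
where $C$ depends only on $m$, $q$ and the pair $(R,R^*)$ up to translation.
\end{lemma}

\begin{proof}
By the local maximum principle \cite[Chapter VII]{Lie}, a solution $g$ to the heat equation in $R^*$ satisfies $\sup_R|g|\le C\|g\|_{L^q(R^*)}$ for every $q>0$. Apply this to each component of $u-N$, and use $\|N\|_{L^q(R^*)}\le C\|N\|_{L^2(R^*)}$.
\end{proof}

\end{document}
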